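\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Se}{\mathcal{S}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Self-expanders asymptotic to two intersecting planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\C$ be the union of two planes in $\R^3$ that meet along a line. We show that a properly embedded self-expander of mean curvature flow which has finite genus and is asymptotic to $\C$ has genus zero: it is a product, a saddle-shaped graph or an annulus. When the planes are orthogonal there are exactly four such expanders, and all their components are discs. This gives a negative answer to the question of Ilmanen and Kusner whether there is a self-expanding finite Scherk tower. On the other hand, we show that two orthogonal planes form the asymptotic cone of a continuum of pairwise non-congruent, properly embedded self-expanders of infinite genus.
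\end{abstract}
\maketitle

\section{Introduction}

Consider a smooth, properly embedded surface $\Sigma\subset\R^3$ without boundary, not necessarily connected, which satisfies
$$\vec H=\tfrac12\, p^\perp ,$$
where $p=(x,y,z)$ is the position vector. We call $\Sigma$ an \emph{expander}. The surfaces $\sqrt t\,\Sigma$ move by mean curvature, and they model the way in which the flow leaves a conical singularity. Equivalently, $\Sigma$ is critical for the area weighted by $e^{|p|^2/4}$.

A basic problem is to determine the expanders that come out of a given cone. Ecker--Huisken \cite{EH} treated Lipschitz graphs. Angenent--Chopp--Ilmanen \cite{ACI} found that a double cone can have several expanders, and a general variational construction is due to Ilmanen \cite{IlmL} and Ding \cite{Ding}. For cones with smooth link there is by now an extensive theory. Bernstein--Wang \cite{BW1,BW2} described the space of expanders and defined a degree for it, Fong--McGrath \cite{FM} proved a symmetry theorem, and Chodosh--Daniels-Holgate--Schulze \cite{CDS} showed that the outermost flows from an isolated conical singularity are modelled on expanders. Recently Shao--Zou \cite{SZ} and Hoffman--Mart\'in--White \cite{HMW} constructed expanders of arbitrarily large finite genus asymptotic to a fixed cone. The latter examples disprove Ilmanen's genus reduction conjecture, see also Chen \cite{Chen}.

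Less is known when the cone has an edge, even if it consists of just two planes. Among minimal surfaces, two planes are desingularised by Scherk's singly periodic towers, for which Meeks--Wolf \cite{MW} proved a uniqueness theorem. In his 1995 lectures \cite[Lecture 2, \S F]{IlmL}, Ilmanen describes a proposal of White to start the flow from two orthogonal planes by opening slits along their common line, joining alternately one pair of opposite quadrants and the other. He then records a question due to Kusner and himself: with finitely many slits, can one obtain a self-expander that is a `finite Scherk tower'?

In this paper we answer this question. Fix $m>0$ and let
$$\C=\{|y|=m|x|\}\subset\R^3 .$$
The two planes are orthogonal when $m=1$. We refer to the $z$-axis as \emph{the axis}.

\begin{definition}
An expander $\Sigma$ is \emph{asymptotic to $\C$} if the area measures of $\sqrt t\,\Sigma$ converge to that of $\C$ as $t\to0$. It has \emph{finite genus} if the total genus of its compact subsurfaces is bounded.
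\end{definition}

There are two obvious examples. Let $x=\varphi(y)$ and $y=\psi(x)$ be the convex expanding curves asymptotic to $x=|y|/m$ and $y=m|x|$, and set
\begin{gather*}
\Omega_-=\{|x|>\varphi(y)\},\qquad \Omega_+=\{|y|<\psi(x)\},\\
\Gamma_\pm=\partial\Omega_\pm,\qquad \D=\Omega_+\setminus\overline{\Omega_-}\subset\R^2 .
\end{gather*}
Then $\Gamma_-\times\R$ and $\Gamma_+\times\R$ are asymptotic to $\C$. Our first result assumes no symmetry, stability or curvature bound.

\begin{theorem}\label{main}
There is a unique function $f:\D\to\R$ which tends to $+\infty$ at $\Gamma_-$ and to $-\infty$ at $\Gamma_+$, and whose graph is an expander asymptotic to $\C$. Every expander of finite genus asymptotic to $\C$ has genus zero, and is one of the following.
\begin{enumerate}
\item One of the products $\Gamma_\pm\times\R$.
\item One of the two \emph{saddles}, that is, the graphs of $f$ and $-f$.
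\item An annulus which is symmetric in the three coordinate planes and whose part in $\{z>0\}$ is a graph.
\end{enumerate}
\end{theorem}

For the cone in the question of Ilmanen and Kusner the list is shorter.

\begin{theorem}\label{orthogonal}
If the planes are orthogonal, there are exactly four expanders of finite genus asymptotic to $\C$: the two products and the two saddles.
\end{theorem}

Each of these four surfaces meets the axis at most once, so that not even one bounded slit can occur. Hence there is no self-expanding finite Scherk tower. The situation changes completely if infinitely many handles are allowed.

\begin{theorem}\label{infinite}
Let the planes be orthogonal. For every $a\in(0,\varphi(0))$ there is an expander $\Sigma_a$ of infinite genus which is asymptotic to $\C$, symmetric in $\{z=0\}$, and contains the point $(a,0,0)$. These expanders fall into a continuum of congruence classes.
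\end{theorem}

To our knowledge these are the first expanders of infinite genus, and $\C$ is the first cone in $\R^3$ known to have uncountably many non-congruent expanders. The handles of $\Sigma_a$ stay within bounded distance of the axis. We do not study their finer structure, and we do not determine for which $m\ne1$ annuli occur.

The following heuristic picture lies behind all three theorems. Regard $z$ as time and the horizontal slices of an expander as the positions of a particle. The particle moves with friction $z/2$ in a potential that has two hills, $\Gamma_-$ and $\Gamma_+$, and between them a valley, the pair of crossing lines. Each passage through the valley is the end of a slit. Finite genus means that the particle comes to rest on a hill. When the hills have equal height, a particle that has once turned back has too little energy to do so, and it oscillates forever.

For the classification we first show that $\Sigma$ converges to one of the products at each end of the axis. The flow $\sqrt t\,\Sigma$ is then graphical for a short time in suitable half-spaces. This allows us to start Alexandrov's reflection argument, in the parabolic form of Chow--Gulliver \cite{CG}, and a sliding argument, without knowing any rate of convergence. For reflection arguments on non-compact minimal surfaces and expanders see Schoen \cite{Schoen} and \cite{FM}. The device of treating separately the region where a flow is close to its initial cone, and localising the stability of an expander in the remaining region, appears for Ricci flow in Gianniotis--Schulze \cite{GS}. Theorem \ref{infinite} is proved by a shooting argument for the Allen--Cahn equation, based on a damped version of the Hamiltonian identity of Gui \cite{Gui}.

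{\bf Outline.} In Section \ref{prelim} we collect facts about flows coming out of $\C$ and prove a localised maximum principle. In Section \ref{finite} we state three lemmata on expanders of finite genus and deduce the classification from them. They are proved in Section \ref{proofs}. In Section \ref{saddle} we construct the saddle, which completes the proofs of Theorems \ref{main} and \ref{orthogonal}. Theorem \ref{infinite} is proved in Section \ref{towers}.

\section{Preliminaries}\label{prelim}

We write $q=(x,y)$ and $\rho=|q|$. The ball in $\R^3$ and the disc in $\R^2$ of radius $r$ about the origin are $B_r$ and $\disc_r$. Hessians are measured in the operator norm. The two sides of $\C$ are
$$\Se=\{|y|<m|x|\},\qquad \Se'=\{|y|>m|x|\}.$$

\subsection{Graphical expanders}
The graph of a function $u$ of one or two variables $q$ satisfies the expander equation if and only if
$$\Q u:=\Big(\delta_{ij}-\frac{u_iu_j}{1+|Du|^2}\Big)u_{ij}+\frac12\,(q\cdot Du-u)=0 .$$
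By \cite{EH}, each Lipschitz, positively $1$-homogeneous function $u_0$ gives rise to an entire Lipschitz solution $u$ with $\sqrt t\,u(\cdot/\sqrt t)\to u_0$. If $u_0$ is smooth away from the origin, comparison with shrinking spheres shows that $u-u_0\to0$ at infinity.

The functions $\varphi$ and $\psi$ are obtained in this way. They are even and strictly convex, lie above their asymptotes, and have bounded first and second derivatives. Differentiating the equation shows that the curvature of an expanding curve is a constant multiple of $e^{-\rho^2/4}$.

\subsection{Varifolds and limit flows}
If an integral $2$-varifold $V$ satisfies $\vec H=p^\perp/2$ in $B_R$, then $\vec H\cdot p\ge0$, and the first variation formula shows that
\begin{equation}\label{mono}
r\mapsto r^{-2}\|V\|(B_r)\quad\text{is non-decreasing on }(0,R].
\end{equation}
The same formula shows that an expander has no compact component.

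An integral varifold is \emph{cyclic} if its associated flat chain mod $2$ has no boundary. By White \cite{W09}, this property is preserved under convergence with locally bounded first variation.

\begin{lemma}\label{regular}
Let $V$ be a cyclic integral $2$-varifold in $\R^3$, stationary for the area with a smooth positive weight. If its density is less than $2$ everywhere, then $V$ is a smooth, properly embedded surface with multiplicity one.
\end{lemma}

\begin{proof}
The link of a tangent cone is a finite geodesic net \cite{AA}. Counted with multiplicity, the number of edges at any of its points is even and less than four. So the link is a single great circle, and Allard's theorem \cite{Allard} applies.
\end{proof}

A sequence of smooth, properly embedded mean curvature flows with uniformly bounded area ratios has a subsequence that converges to an integral Brakke flow \cite{Ilm94}. Almost every time slice of the limit, and of each of its tangent flows, is cyclic \cite{W09}. Near a point of Gaussian density one the limit is smooth, and so is the convergence \cite{W05,SW}.

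\subsection{Flows coming out of two planes}
We say that an integral Brakke flow $(\mu_t)_{t>0}$ \emph{comes out of $\C$} if $\mu_t(B_r)\le Cr^2$ for all $r,t$, and $\mu_t$ converges to the area measure of $\C$ as $t\to0$. By \eqref{mono} this is the case for $\sqrt t\,\Sigma$ whenever $\Sigma$ is asymptotic to $\C$.

\begin{lemma}\label{density}
Let $(\mu_t)$ come out of $\C$.
\begin{enumerate}
\item The support of $\mu_t$ lies within distance $2\sqrt t$ of $\C$.
\item The Gaussian density ratios centred at $(p,t)$ are at most $e^{-d_1^2/4t}+e^{-d_2^2/4t}$, where $d_1,d_2$ are the distances from $p$ to the two planes.
\item If the Gaussian density at $(p,t)$ is $2$, then $\mu_s$ is the area measure of $\C$ for all $s<t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows by comparison with shrinking spheres, and the second from Huisken's monotonicity formula \cite{Huisken,IlmS}. In the third case $p$ lies on the axis and equality holds in that formula. Hence the flow shrinks self-similarly about $(p,t)$ during $(0,t)$. Letting $s\to0$ identifies the shrinker as $\C$.
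\end{proof}

In particular, such flows have uniformly bounded area ratios in all balls.

\begin{lemma}\label{wings}
Let $\Sigma$ be asymptotic to $\C$. Outside some solid cylinder $\{\rho\le R_0\}$, the surface $\Sigma$ consists of four graphs, one over each half-plane of $\C$. The graph functions and all their derivatives tend to zero as $\rho\to\infty$, uniformly in $z$.
\end{lemma}

\begin{proof}
Let $p_j\in\Sigma$ with $\rho(p_j)\to\infty$. By Lemma \ref{density}(1), a subsequence of $\C-p_j$ converges to a plane. By Lemma \ref{density}(2), the flows $\sqrt t\,\Sigma-p_j$ have Gaussian density ratios at most $1+o(1)$ on compact sets. By \cite{W05} they subconverge smoothly and with multiplicity one for $t>0$. Comparison with large spheres shows that the limit lies in the plane. At time $1$ it contains the origin, so it is the whole plane.

It follows that, far from the axis, the projection from $\Sigma$ to $\C$ is an injective, proper local diffeomorphism, and that the stated decay holds. Its image contains either all or none of the far part of each half-plane. The second possibility is excluded by the convergence of the area measures.
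\end{proof}

As $\Sigma$ is properly embedded, $\R^3\setminus\Sigma$ is the disjoint union of two open sets $\Omega$ and $\Omega'$, each with boundary $\Sigma$. By Lemma \ref{wings} we can label them so that $\Omega$ contains all points of $\Se$, and $\Omega'$ all points of $\Se'$, at distance more than $2$ from $\C$. We denote by $\nu$ the unit normal that points out of $\Omega$. Its vertical component satisfies
\begin{equation}\label{jacobi}
\Delta_\Sigma\nu_3+\tfrac12\,p\cdot\nabla\nu_3+|A|^2\nu_3=0 .
\end{equation}
Recall also that expanders are real analytic.

\subsection{A localised maximum principle}

\begin{lemma}\label{maxprin}
Let $(N_t)_{t\in(t_0,t_1]}$, $t_0\ge0$, be a smooth, properly embedded mean curvature flow, and let $\Pi$ be a closed half-space or $\R^3$. Put $\mathcal N=\{(p,t):p\in N_t\cap\Pi\}$. Let $F$ be continuous on $\Pi\times(t_0,t_1]$ and bounded above on $\mathcal N$, with
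$$\limsup_{t\to t_0}\ \sup_{N_t\cap\Pi}F\le0 .$$
Suppose that, near each point of $\mathcal N$ where $F>0$, the function $F$ is smooth and satisfies
\begin{equation}\label{Fcond}
|DF|\ge\frac1K,\qquad |D^2F|\le\frac K{\sqrt t},\qquad \partial_tF\le\Delta F-D^2F(n,n),
\end{equation}
where $n=DF/|DF|$. Let $\chi\ge0$ be a smooth function on $\R^3$ with $|D\chi|,|D^2\chi|\le\kappa$, and suppose that $F\le\chi$ on $N_t\cap\partial\Pi$ for all $t$. Then
$$F\le\chi+\kappa\,(4K^2\sqrt t+3t)\quad\text{on }\mathcal N .$$
\end{lemma}

\begin{proof}
Let $\nu_N$ be a unit normal of $N_t$. The sine of the angle between $\nu_N$ and $n$ is $|\nabla^{N_t}F|/|DF|$. Hence, where $F>0$,
$$\Big(\frac{d}{dt}-\Delta_{N_t}\Big)F\le D^2F(\nu_N,\nu_N)-D^2F(n,n)\le\frac{2K^2}{\sqrt t}\,|\nabla^{N_t}F| .$$
For $\delta>0$ consider
$$\Phi=F-\chi-\delta\sqrt{1+|p|^2}-(\kappa+\delta)(4K^2\sqrt t+3t).$$
On $\mathcal N$ this function is negative for $t$ near $t_0$, for $p\in\partial\Pi$, and for $|p|$ large. At a first zero we would have $F>0$ and $|\nabla^{N_t}F|\le\kappa+\delta$, and therefore
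$$0\le\Big(\frac{d}{dt}-\Delta_{N_t}\Big)\Phi\le(\kappa+\delta)\Big(\frac{2K^2}{\sqrt t}+2-\frac{2K^2}{\sqrt t}-3\Big)<0 .$$
Thus $\Phi<0$, and we let $\delta\to0$.
\end{proof}

If $\{x=u(y,z)\}$ is part of an expander and $D^2u$ is bounded, then
\begin{equation}\label{graphF}
F=x-\sqrt t\,u\big(y/\sqrt t,z/\sqrt t\big)
\end{equation}
satisfies \eqref{Fcond}, because each of its level sets moves by mean curvature. The same is true of $-F$, and of the functions obtained from these by rigid motions.

\begin{corollary}\label{comparison}
Let $(N_t)_{t>0}$ be a smooth, properly embedded mean curvature flow.
\begin{enumerate}
\item If $N_t$ is non-empty and lies within distance $C\sqrt t$ of $\{x=|y|/m\}$ for all $t$, then $N_t=\sqrt t\,\{x=\varphi(y)\}$. The corresponding statement holds for the other three sectors of $\C$.
\item Let $U$ be one side of an expander with bounded curvature and a tubular neighbourhood of uniform width. Suppose that $N_t$ has bounded curvature on compact time intervals, and let $\Pi$ be as in Lemma \ref{maxprin}. If $N_t\cap\sqrt t\,U$ is disjoint from $\Pi$ for $t=t_0>0$ and from $\partial\Pi$ for all $t\ge t_0$, then it is disjoint from $\Pi$ for all $t\ge t_0$.
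\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Lemma \ref{maxprin} to $\pm(x-\sqrt t\,\varphi(y/\sqrt t))$ with $\Pi=\R^3$ and $\chi=0$.

For (2), fix $t_1>t_0$ and let $d$ be the signed distance to $\sqrt t\,\partial U$, positive in $\sqrt t\,U$. There is $r_0>0$ such that, for $t\in[t_0,t_1]$ and $0<d<r_0$, the function $d$ is smooth and
$$\partial_td-\Delta d=\sum_i\frac{\kappa_i^2\,d}{1-\kappa_id}\le Cd .$$
Here the $\kappa_i$ are the principal curvatures at the nearest point. Both flows have bounded speed, so $d\le C(t-t_0)$ on $N_t\cap\Pi$. Hence Lemma \ref{maxprin} applies to $F=e^{-Ct}d$ and $\chi=0$ on a time interval of definite length, and gives $d\le0$ there. After finitely many such steps we reach $t_1$.
\end{proof}

\section{Expanders of finite genus}\label{finite}

In this section and the next, $\Sigma$ is an expander of finite genus asymptotic to $\C$. The assumption on the genus enters only through the first of the following three lemmata.

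\begin{lemma}[Behaviour along the axis]\label{ends}
As $\lambda\to+\infty$, the surfaces $\Sigma-\lambda e_3$ converge smoothly on compact sets, with multiplicity one, to $\Gamma_-\times\R$ or to $\Gamma_+\times\R$. The same holds as $\lambda\to-\infty$, possibly with the other limit.
\end{lemma}

Accordingly we say that $\Sigma$ has \emph{type} $-$ or $+$ at the top ($\lambda\to+\infty$) and at the bottom ($\lambda\to-\infty$). The sets $\Omega-\lambda e_3$ converge to the corresponding $\Omega_\pm\times\R$. Lemmata \ref{wings} and \ref{ends} imply that $\Sigma$ has bounded curvature and a tubular neighbourhood of uniform width.

\begin{lemma}[Reflection]\label{reflection}
Let the unit vector $e$ and the side $U$ of $\Sigma$ be chosen in one of the following ways:
\begin{itemize}
\item $e=\pm e_1$ and $U=\Omega'$;
\item $e=\pm e_2$ and $U=\Omega$;
\item $e=\pm e_3$, with $U=\Omega$ if $\Sigma$ has type $-$ in the direction $e$, and $U=\Omega'$ if it has type $+$.
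\end{itemize}
If $p\in U$ and $p\cdot e>0$, then the closed segment from $p$ to its mirror image $p-2(p\cdot e)e$ lies in $U$.
\end{lemma}

\begin{lemma}[Sliding]\label{sliding}
Suppose that $\Sigma$ has type $-$ at the top. Let $\tilde\Sigma$ be an expander of finite genus, asymptotic to $\C$, which has type $+$ at the bottom. Then $\tilde\Sigma+se_3$ is disjoint from $\Omega$ for every $s>0$.
\end{lemma}

We postpone their proofs and first derive the classification.

\begin{theorem}\label{classification}
Suppose that $\Sigma$ is not one of the products $\Gamma_\pm\times\R$.
\begin{enumerate}
\item If $\Sigma$ has type $-$ at the top and $+$ at the bottom, then it is the graph of a function $f:\D\to\R$ that tends to $+\infty$ at $\Gamma_-$ and to $-\infty$ at $\Gamma_+$. There is at most one such expander.
\item If $\Sigma$ has type $-$ at the top and at the bottom, then it is an annulus as in Theorem \ref{main}(3). In this case, if the expander in (1) exists, then $f(0)>0$.
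\end{enumerate}
\end{theorem}

The other two combinations of types reduce to these. One reflects in $\{z=0\}$, or exchanges $x$ with $y$ and $m$ with $1/m$.

\begin{proof}
By Lemma \ref{reflection}, $\Omega$ is symmetric in $\{x=0\}$ and in $\{y=0\}$. Moreover, lines parallel to $e_2$ meet $\Omega$ in symmetric intervals, and lines parallel to $e_1$ meet $\Omega'$ in symmetric intervals. These intervals may be empty.

The function $\nu_3$ cannot vanish on an open set. Otherwise, by analyticity, some component of $\Sigma$ is invariant under vertical translations. By Lemma \ref{ends} and the symmetries, $\Sigma$ then contains one of the products. The rest of $\Sigma$ is compact by Lemmata \ref{wings} and \ref{ends}, so it is empty, contrary to our assumption.

(1) Lemma \ref{reflection} with $e=e_3$ and $e=-e_3$ gives $\nu_3\ge0$ in $\{z>0\}$ and in $\{z<0\}$. By \eqref{jacobi} and the strong maximum principle, $\nu_3>0$ everywhere. Thus a rising vertical line leaves $\Omega$ whenever it meets $\Sigma$, and it can do so at most once. Hence $\Sigma$ is the graph of a function $f$ over an open set.

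By Lemma \ref{ends}, a vertical line over a point of $\D$ starts in $\Omega$ and ends in $\Omega'$. A vertical line over a point outside $\overline\D$ starts and ends on the same side. So the domain of $f$ is $\D$. Since $\Sigma$ is closed, $|f|\to\infty$ at $\partial\D$, and Lemma \ref{ends} determines the signs. If $\tilde f$ is a second such function, Lemma \ref{sliding} gives $\tilde f+s\ge f$ for all $s>0$. Exchanging the roles of $f$ and $\tilde f$, we obtain $\tilde f=f$.

(2) Now $\Omega$ is also symmetric in $\{z=0\}$, and vertical lines meet it in symmetric intervals. As before, $\nu_3>0$ in $\{z>0\}$.

An embedded surface meets a plane of symmetry orthogonally, unless it locally coincides with it. The latter is impossible here, because $\Sigma$ is analytic and lies within distance $2$ of $\C$. So $\Sigma$ meets the three coordinate planes orthogonally. It follows that $0\notin\Sigma$, and that $\Sigma$ is transverse to the $x$-axis.

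Suppose that $0\in\Omega'$. By the interval properties, $\Omega$ is disjoint from the $y$-axis, and hence from the plane $\{x=0\}$. By orthogonality, so is $\Sigma$. Corollary \ref{comparison}(1), applied to the two halves of $\sqrt t\,\Sigma$, then gives $\Sigma=\Gamma_-\times\R$, which we have excluded.

Therefore $0\in\Omega$. The $x$-axis is then disjoint from $\Omega'$, and by transversality it lies in $\Omega$. Thus
$$\Omega\cap\{z=0\}=\{|y|<h(x)\}$$
for a function $h:\R\to(0,\infty)$. A discontinuity of $h$ would give a segment in $\Sigma$ parallel to $e_2$. By analyticity it would extend to a whole line, which is impossible. So $h$ is continuous.

By Lemma \ref{ends} and the interval property, vertical lines over $\Omega_-$ lie in $\Omega$, while those over the complement of $\overline{\Omega_-}$ eventually leave $\Omega$. The curves $\Gamma_-$ do not touch $\{|y|=h(x)\}$, since the vertical line over a point of contact would lie in $\Sigma$. We conclude that vertical projection is a homeomorphism from $\Sigma\cap\{z\ge0\}$ onto
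$$\{|y|\le h(x)\}\setminus\overline{\Omega_-}.$$
This set is an open disc together with two disjoint open boundary arcs. Its double along these arcs is an annulus.

Finally, let $f$ be as in (1). By Lemma \ref{sliding}, $(0,0,f(0)+s)\notin\Omega$ for all $s>0$. Since $\Omega$ contains a neighbourhood of the origin, $f(0)>0$.
\end{proof}

\section{Proofs of Lemmata \ref{ends}, \ref{reflection} and \ref{sliding}}\label{proofs}

\subsection{Behaviour along the axis}
The first claim below is an instance of the principle, used by Ilmanen in \cite{IlmS}, that limits of embedded flows of bounded genus do not cross themselves. We give a direct argument.

\begin{proof}[Proof of Lemma \ref{ends}]
Let $|\lambda_j|\to\infty$. After passing to a subsequence, the flows
$$M^j_t=\sqrt t\,\Sigma-\lambda_je_3$$
converge to an integral Brakke flow $(\mu_t)$. By Lemma \ref{wings}, $\mu_t$ consists of four smooth graphs outside $\{\rho\le R_0\sqrt t\}$. Together with the bound on the area ratios, the same lemma shows that $(\mu_t)$ comes out of $\C$.

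For $s\in\R$ and $\alpha_j=1+s/\lambda_j$ we have
$$M^j_{\alpha_j^2t}=\alpha_jM^j_t+se_3 .$$
Since $\alpha_j\to1$, the limit flow is invariant under vertical translations.\\[1ex]
{\bf Claim 1:} {\it All Gaussian densities of $(\mu_t)$ are less than $2$.}

Otherwise, by Lemma \ref{density}, the limit is the static flow of $\C$ on some time interval. On a compact subinterval the convergence is smooth away from the axis, and the space-time integrals of $|\vec H|^2$ over $B_6$ are bounded. So we can choose time slices $N_j$ that converge smoothly to $\C$ away from the axis, have bounded area ratios, and satisfy
\begin{equation}\label{L2}
\int_{N_j\cap B_6}|\vec H|^2\le C .
\end{equation}

Let $B\subset B_6$ be an open unit ball centred on the axis. Outside a thin tube about the axis, $N_j\cap B$ consists of four sheets. We show that for large $j$ they lie in a single component of $N_j\cap B$.

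If not, then along a subsequence there are components $N_j'$ that contain a fixed, non-empty, proper subset of the sheets. They converge as varifolds to the union of the corresponding half-discs. By \eqref{L2}, the first variation of this union has no singular part on the axis. So the conormals of the half-discs add up to zero, and $N_j'$ contains exactly two opposite sheets. Join these sheets by a half-circle about the axis, and close it up by a path in $N_j'$. The resulting loop meets $(N_j\cap B)\setminus N_j'$ exactly once, and transversally. This is impossible, because that surface is properly embedded in the ball $B$.

Apply this to the unit balls centred at $-3e_3$, $0$ and $3e_3$, and call the resulting components $P_1,P_2,P_3$. In three of the half-planes of $\C$ take the rectangle $\{\frac12\le\rho\le2,\ |z|\le5\}$. Let $A_1,A_2,A_3$ be the parts of $N_j$ that lie over these rectangles and outside the three balls. The six regions are connected and disjoint, and each $P_i$ shares a boundary arc with each $A_k$. Hence $N_j\cap B_6$ contains an embedded copy of the graph $K_{3,3}$, and so it has positive genus. The corresponding parts of $\Sigma$ leave every compact set as $j\to\infty$. This contradicts the finiteness of the genus and proves the claim.\\[1ex]
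{\bf Claim 2:} {\it The flow $(\mu_t)$ is $\sqrt t\,\Gamma_-\times\R$ or $\sqrt t\,\Gamma_+\times\R$, with multiplicity one.}

At a positive time, every tangent flow is given for negative times by a cyclic, vertically invariant shrinker. The densities of this shrinker are at most the Gaussian density of the point, which is less than $2$. By Lemma \ref{regular} the shrinker is smooth and embedded, with multiplicity one. Hence it is a plane or a round cylinder \cite{AL,CM}. In the first case the flow is smooth near the point.

In the second case, all tangent flows of the planar cross-section of $(\mu_t)$ at the point are shrinking circles. These are smooth away from the space-time origin, and empty at positive times. So near the point the cross-section is a single closed curve that disappears there, and nothing is left nearby at later times.

It follows that a closed component of the cross-section can be continued backwards smoothly to all earlier positive times. Its enclosed area increases as $t$ decreases. However, it stays in $\{\rho\le R_0\sqrt t\}$, which is absurd. Thus there are no closed components and no singular points.

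The cross-section therefore consists of two disjoint smooth curves with four ends in total. Since they do not cross, each joins two adjacent ends, and the pairing does not depend on $t$. Corollary \ref{comparison}(1) now gives the claim.\\[1ex]
As the limit is smooth and has multiplicity one, the convergence is smooth. The set of subsequential limits of the continuous path $\Sigma-\lambda e_3$, as $\lambda\to+\infty$, is connected and has at most two elements. So it has exactly one. The same applies as $\lambda\to-\infty$.
\end{proof}

\subsection{Reflection}
We first note a consequence of Lemmata \ref{wings} and \ref{ends}. For each pair $(e,U)$ in Lemma \ref{reflection} and for large $Z$, the set $U\cap\{p\cdot e\ge Z\}$ is the disjoint union of two regions, each bounded by a graph over a half-plane. For example, if $\Sigma$ has type $-$ at the top, then
\begin{equation}\label{top}
\Omega=\{x>u_1(y,z)\}\cup\{-x>u_2(y,z)\}\quad\text{in }\{z\ge Z\},
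\end{equation}
where $u_i-|y|/m$, $Du_i$ and $D^2u_i$ are bounded. Similarly,
\begin{equation}\label{side}
\Omega'=\{y>v_1(x,z)\}\cup\{-y>v_2(x,z)\}\quad\text{in }\{x\ge Z\},
\end{equation}
where $v_i-mx$, $Dv_i$ and $D^2v_i$ are bounded. The other cases differ from these only by exchanging $x$ and $y$ and by changes of sign.

\begin{proof}[Proof of Lemma \ref{reflection}]
Let $\Pi=\{p\cdot e\ge1\}$, and let $N_t$ be the reflection of $\sqrt t\,\Sigma$ in $\partial\Pi$. We claim that
\begin{equation}\label{disjoint}
N_t\cap\Pi\cap\sqrt t\,U=\emptyset\quad\text{for all }t>0 .
\end{equation}
There is no intersection on $\partial\Pi$, because $N_t$ and $\sqrt t\,\Sigma$ agree there.

For $t\le t_0:=Z^{-2}$ we have $\Pi\cap\sqrt t\,U=\{F_1>0\}\cup\{F_2>0\}$, with functions $F_i$ of the form \eqref{graphF}. Moreover
\begin{equation}\label{initial}
F_i\le C\sqrt t\quad\text{on }N_t\cap\Pi .
\end{equation}
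Indeed, $N_t$ lies within $2\sqrt t$ of the reflected cone. In case \eqref{top} that cone is $\C$ itself, and $F_i\le|x|-|y|/m+C\sqrt t$. In case \eqref{side} it is $\{|y|=m|x-2|\}$, while $F_i\le|y|-mx+C\sqrt t$, and $|x-2|\le x$ in $\Pi$. This proves \eqref{initial}.

Lemma \ref{maxprin} with $\chi=0$ now gives $F_i\le0$ on $N_t\cap\Pi$, which is \eqref{disjoint} for $t\le t_0$. Corollary \ref{comparison}(2) extends it to all $t$.

After rescaling, \eqref{disjoint} says that if $p\in U$ and $0<s\le p\cdot e$, then the reflection of $p$ in the plane $se+e^\perp$ does not lie on $\Sigma$. As $s$ varies, these reflections trace out the segment in the statement, apart from its far endpoint. So this half-open segment lies in $U$. The mirror image of $U\cap\{p\cdot e>0\}$ in $e^\perp$ is therefore an open subset of $\overline U$, and hence of $U$.
\end{proof}

\subsection{Sliding}

\begin{proof}[Proof of Lemma \ref{sliding}]
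Set
\begin{align*}
M_t&=\sqrt t\,\Sigma, & \Omega_t&=\sqrt t\,\Omega,\\
N_t&=\sqrt t\,\tilde\Sigma+3e_3, & O_t&=\sqrt t\,\tilde\Omega'+3e_3,
\end{align*}
where $\tilde\Omega'$ is the side of $\tilde\Sigma$ that corresponds to $\Se'$. By scaling, we have to show that $N_t\cap\Omega_t=\emptyset$ for all $t>0$. By Corollary \ref{comparison}(2), it suffices to do so for $t\le t_0$, with $t_0>0$ as small as we like.

For small $t$ there are functions $F_1,F_2$ on $\{z\ge1\}$ and $G_1,G_2$ on $\{z\le2\}$, all of the form \eqref{graphF}, with
$$\partial_xF_1=-\partial_xF_2=\partial_yG_1=-\partial_yG_2=1,$$
such that $F=\max(F_1,F_2)$ and $G=\max(G_1,G_2)$ satisfy
\begin{align*}
\Omega_t=\{F>0\},\quad M_t=\{F=0\}\qquad&\text{in }\{z\ge1\},\\
O_t=\{G>0\},\quad N_t=\{G=0\}\qquad&\text{in }\{z\le2\}.
\end{align*}
They satisfy \eqref{Fcond} and are $L$-Lipschitz in space, with $K$ and $L$ independent of $t$. Both flows lie within $2\sqrt t$ of $\C$. Hence $F\le C\sqrt t$ on $N_t$ and $G\le C\sqrt t$ on $M_t$, wherever these functions are defined. In particular, the number
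$$\beta=\sup_{0<t\le t_0}\max\Big\{0,\ \sup_{N_t\cap\{z\ge3/2\}}F,\ \sup_{M_t\cap\{z\le3/2\}}G\Big\}$$
is finite.

Let $p\in N_t\cap\Omega_t\cap\{z\le2\}$, and say $G_1(p)=0$. The ray from $p$ in the direction $e_2$ leaves $\Omega_t$ at some point $p'\in M_t$. (If $G_2(p)=0$, use $-e_2$ instead.) This point has the same height as $p$, and
\begin{equation}\label{transfer}
G(p')\ge|p-p'|>0 .
\end{equation}
If the height is $1$, then $F(p)=F(p)-F(p')\le LG(p')\le L\beta$. Thus $F\le L\beta$ on $N_t\cap\{z=1\}$. In the same way, using rays parallel to $e_1$, we get $G\le L\beta$ on $M_t\cap\{z=2\}$.

Apply Lemma \ref{maxprin} to $F_1$ and $F_2$ on $N_t\cap\{z\ge1\}$, with $\chi=L\beta\,\eta(z)$. Here $\eta$ is a fixed cut-off function with $\eta(1)=1$ and $\eta=0$ on $[3/2,\infty)$. This yields $F\le C\beta\sqrt{t_0}$ on $N_t\cap\{z\ge3/2\}$. Similarly, $G\le C\beta\sqrt{t_0}$ on $M_t\cap\{z\le3/2\}$. Hence $\beta\le C\beta\sqrt{t_0}$ with $C$ independent of $t_0$, and so $\beta=0$ if $t_0$ is small.

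Consequently $N_t\cap\Omega_t$ has no point in $\{z\ge3/2\}$. By \eqref{transfer}, it has none in $\{z\le3/2\}$ either.
\end{proof}

\section{The saddle and Theorems \ref{main} and \ref{orthogonal}}\label{saddle}

\subsection{Approximation by entire graphs}
Let
$$f_0=\frac{m^2x^2-y^2}{\rho},$$
and let $u_k$ be the entire solution of $\Q u_k=0$ asymptotic to $kf_0$. Denote by $\C_k$ the graph of $kf_0$. As $k\to\infty$, the cones $\C_k$ converge to $\C$ smoothly away from the axis. They lie in algebraic surfaces of degree four, so their area ratios are uniformly bounded, and they converge to $\C$ as measures as well.

We must show that the centres of the graphs do not escape along the axis.

\begin{lemma}\label{centre}
The numbers $u_k(0)$ are bounded.
\end{lemma}

\begin{proof}
Choose a smooth, non-increasing function $G\ge0$ on $(0,\infty)$, with $G(s)=1/s$ near $0$ and $G(s)=0$ for $s\ge\varphi(0)/2$. On $\{|x|<\varphi(y)\}$ define
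$$g=G(\varphi(y)-|x|).$$
This function is smooth and vanishes near $\{x=0\}$. For $x>0$ put $s=\varphi(y)-x$. Then
\begin{align*}
\Q g={}&\frac{G''|Ds|^2}{1+G'^2|Ds|^2}+G'\varphi''\,\frac{1+G'^2}{1+G'^2(1+\varphi'^2)}\\
&-\frac12G'\,(\varphi-y\varphi')+\frac12(sG'-G).
\end{align*}
Since $G'\le0\le\varphi''$, the second term is at most $G'\varphi''/(1+\varphi'^2)$. By $\Q\varphi=0$ this cancels the third term. The last term is non-positive. The first is bounded, because $1\le|Ds|\le C$ and $G''/(1+G'^2)$ is bounded. Hence $\Q(g+Z)=\Q g-Z/2\le0$ for a large constant $Z$.

The function $u_k-g-Z$ tends to $-\infty$ at the boundary of $\{|x|<\varphi(y)\}$. At infinity in this region its upper limit is at most $-Z$, since $u_k-kf_0\to0$ and $\varphi-|y|/m\to0$. At a positive maximum we would have $0=\Q u_k<\Q(g+Z)\le0$. So $u_k\le g+Z$, and in particular $u_k(0)\le Z$. The lower bound follows in the same way, using $\psi$ in place of $\varphi$.
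\end{proof}

\subsection{Passing to the limit}
Extend the upward normal $\nu^k$ of the graph of $u_k$ by vertical translation. Then
$$\Div\big(e^{|p|^2/4}\nu^k\big)=\tfrac12e^{|p|^2/4}\,(z-u_k)\,\nu^k_3 ,$$
which has the sign of $z-u_k$. By the divergence theorem, the subgraph $E_k=\{z<u_k\}$ locally minimises the weighted perimeter. By the compactness and regularity theory for minimising boundaries in dimension three, a subsequence of the graphs converges smoothly and with multiplicity one to an expander $\Sigma=\partial E$. It has genus zero and satisfies $\nu_3\ge0$. By Lemma \ref{centre} it meets the axis.

We check that $\Sigma$ is asymptotic to $\C$. Comparison with shrinking spheres shows that $E$ agrees with $\Se$ outside the $2$-neighbourhood of $\C$. So $\sqrt t\,E\to\Se$ in $L^1_{loc}$. For $0\le\zeta\in C^2_c(\R^3)$, lower semicontinuity of the perimeter gives
$$\liminf_{t\to0}\int_{\sqrt t\,\Sigma}\zeta\ge\int_\C\zeta .$$
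On the other hand, \eqref{mono} and the evolution of area under the flow give
$$\int_{\sqrt t\,\partial E_k}\zeta\le\int_{\C_k}\zeta+C(\zeta)\,t,$$
with $C(\zeta)$ independent of $k$. Letting first $k\to\infty$ and then $t\to0$, we obtain the opposite inequality.

\subsection{Proofs of Theorems \ref{main} and \ref{orthogonal}}

\begin{proof}[Proof of Theorem \ref{main}]
The classification and the uniqueness of $f$ are contained in Theorem \ref{classification}. The expander just constructed is not a product, because it meets the axis. It is not an annulus, because $\nu_3$ does not change sign. Hence it is a saddle, and $f$ exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orthogonal}]
For $m=1$, the function $-f(y,x)$ has the properties that characterise $f$. Thus $f(x,y)=-f(y,x)$, and so $f(0)=0$. By Theorem \ref{classification}(2) there is no annulus of type $-$. Exchanging $x$ and $y$ shows that there is none of type $+$.
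\end{proof}

\section{Expanders of infinite genus and Theorem \ref{infinite}}\label{towers}

From now on $m=1$. Fix $a\in(0,\varphi(0))$ and put $p_0=(a,0,0)$. We construct solutions of a weighted Allen--Cahn equation that vanish at $p_0$, and then pass to the limit.

Let $w=e^{\rho^2/4}$ and $W(s)=\frac9{32}(1-s^2)^2$. With this normalisation $\int_{-1}^1\sqrt{2W}=1$, and $\tanh(3s/4)$ is the one-dimensional transition profile.

\subsection{The planar problem}
Expanding curves are the geodesics of the metric $w^2(dx^2+dy^2)$, which is complete and negatively curved. In this metric the discs $\disc_R$, the four sectors and the set $\overline\D$ are convex. The curvature of $\Gamma_-$ is a multiple of $e^{-\rho^2/4}$, so $\varphi''\le Ce^{-y^2/2}$. Integrating twice gives $0<\varphi-|y|\le Cy^{-2}e^{-y^2/2}$. It follows that
\begin{equation}\label{width}
\ell(r):=\int_{\partial\disc_r\cap\overline\D}w\quad\text{is bounded, and}\quad\lim_{r\to\infty}\ell(r)=0 .
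\end{equation}

Fix a large $R$ and consider the four points of $\partial\disc_R$ where $|x|=|y|$. There are exactly two shortest ways of joining them in pairs. Both consist of geodesic arcs between adjacent points, and they are exchanged by $\tau(x,y)=(y,x)$. Call them $\Gamma^R_-\subset\{|y|\le|x|\}$ and $\Gamma^R_+$.

By convexity, $\Gamma^R_\pm\subset\overline\D$. By \eqref{width} and the convexity of the distance to a geodesic, $\Gamma^R_\pm\to\Gamma_\pm$ as $R\to\infty$. Let $\Omega^R_-\subset\Omega^R_+$ be the regions of $\disc_R$ bounded by $\Gamma^R_\pm$ and by the arcs $\partial\disc_R\cap\{|y|<|x|\}$. We take $R$ so large that $(a,0)\in\Omega^R_+\setminus\overline{\Omega^R_-}$.

For $\eps>0$ let $J_0$ be the minimum of
$$J(v)=\int_{\disc_R}\Big(\frac\eps2|Dv|^2+\frac{W(v)}\eps\Big)w$$
among functions with boundary values
$$g=\tanh\Big(\frac{3(x^2-y^2)}{8R\eps}\Big)\quad\text{on }\partial\disc_R .$$
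If $g'$ denotes the derivative with respect to arclength, then
\begin{equation}\label{bdry}
\lim_{\eps\to0}\int_{\partial\disc_R}\Big(\frac\eps2|g'|^2+\frac{W(g)}\eps\Big)=4 .
\end{equation}

Minimisers are smooth, with values in $[-1,1]$. The set of minimisers is closed under $v\mapsto-v\circ\tau$, and under taking pointwise minima and maxima. So there are minimisers $v_-\le v_+$ with $v_+=-v_-\circ\tau$.

The functionals $J$ $\Gamma$-converge to the weighted length with the corresponding boundary condition \cite{ORS}; the smooth positive weight does not affect that result. Hence, as $\eps\to0$,
\begin{equation}\label{planarlimit}
v_\pm\to2\cdot\mathbf 1_{\Omega^R_\pm}-1\quad\text{in }L^1(\disc_R),
\end{equation}
and the energy measures of $v_\pm$ converge on $\overline{\disc_R}$ to the weighted length measures of $\Gamma^R_\pm$.

The convergence \eqref{planarlimit} is locally uniform on $\overline{\disc_R}\setminus\Gamma^R_\pm$. Indeed, near a point of this set the energy tends to zero. Suppose that the limit there is $1$. By Fubini's theorem, the point has neighbourhoods of definite size in $\overline{\disc_R}$ on whose boundaries $v_\pm\ge1-\delta$, with $\delta\to0$. Comparison with $\max(|v_\pm|,1-\delta)$ then shows that $v_\pm\ge1-\delta$ inside. In particular, for small $\eps$,
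\begin{equation}\label{signs}
v_-(a,0)<0<v_+(a,0).
\end{equation}

\begin{lemma}\label{path}
There is a constant $C_0$, independent of $R$, with the following property. For all sufficiently small $\eps$, depending on $R$, there is a smooth family $(g_\sigma)_{\sigma\in[0,1]}$ of smooth functions on $\overline{\disc_R}$ with $g_0=v_-$, $g_1=v_+$,
$$v_-\le g_\sigma\le v_+\qquad\text{and}\qquad J(g_\sigma)\le J_0+C_0 .$$
\end{lemma}

\begin{proof}
Let $\xi$ be a smooth non-decreasing function that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. With $r=\sigma(R+2\eps)$, put
$$g_\sigma=v_-+(v_+-v_-)\,\xi\Big(\frac{r-\sqrt{\rho^2+\eps^2}}{\eps}\Big).$$
This function equals $v_+$ inside, and $v_-$ outside, the annulus $A=\{|\rho-r|<2\eps\}\cap\disc_R$. By symmetry, $v_+$ and $v_-$ have the same energy on every disc centred at the origin. So $J(g_\sigma)-J_0$ is at most the energy of $g_\sigma$ on $A$.

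Since $\sqrt W$ is Lipschitz on $[-1,1]$, this energy is bounded by a universal constant times the sum of the energies of $v_\pm$ on $A$ and
$$\frac1\eps\int_A(v_+-v_-)^2\,w\le4\sup_{s\le R}\int_{\partial\disc_s}(v_+-v_-)^2\,w .$$
The energies of $v_\pm$ on $A$ tend to zero uniformly in $r$, because the limit measures give no mass to any circle about the origin. Moreover, $v_+-v_-\to0$ locally uniformly on $\overline{\disc_R}\setminus\overline\D$. So the upper limit of the last supremum is at most $4\sup\ell$, and the lemma follows from \eqref{width}.
\end{proof}

\subsection{Shooting}
On the cylinder $Z_R=\disc_R\times(-R,R)$ consider the problem
\begin{equation}\label{AC}
\eps^2\Big(\Delta u+\frac12\,p\cdot Du\Big)=W'(u)\ \text{ in }Z_R,\qquad u=g_\sigma(x,y)\ \text{ on }\partial Z_R .
\end{equation}
Regarded as functions on $Z_R$, both $v_-$ and $v_+$ satisfy the differential equation. Let $\mathcal K$ be the closed convex set of functions $u\in C^0(\overline{Z_R})$ that are even in $z$ and satisfy $v_-\le u\le v_+$. Since $Z_R$ is convex, solutions in $\mathcal K$ belong to $H^2(Z_R)$.

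\begin{lemma}\label{hamiltonian}
Let $u\in\mathcal K$ solve \eqref{AC}, and put $I(z)=\int_{\disc_R}\frac\eps2u_z^2\,w$. Then
$$\int_0^RzI(z)\,dz\le J(g_\sigma)-J_0\le C_0 .$$
In particular, $u=v_-$ if $\sigma=0$, and $u=v_+$ if $\sigma=1$.
\end{lemma}

\begin{proof}
We have $u_z=0$ on the lateral boundary. Integration by parts in $(x,y)$ therefore gives
$$\frac d{dz}J(u(\cdot,z))=\int_{\disc_R}\eps\Big(u_{zz}+\frac z2u_z\Big)u_z\,w=I'(z)+zI(z).$$
As $u$ is even, $I(0)=0$. Hence
$$\int_0^RzI(z)\,dz=J(g_\sigma)-I(R)-J(u(\cdot,0))\le J(g_\sigma)-J_0 .$$
For $\sigma\in\{0,1\}$ the right-hand side vanishes, so that $u$ does not depend on $z$.
\end{proof}

\begin{lemma}\label{shoot}
For small $\eps$ there are $\sigma\in(0,1)$ and a solution $u\in\mathcal K$ of \eqref{AC} with $u(p_0)=0$.
\end{lemma}

\begin{proof}
Fix $\Lambda\ge\max_{[-1,1]}W''$. For $u\in\mathcal K$, let $U=T_\sigma u$ be the solution of
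$$-\eps^2\Big(\Delta U+\frac12\,p\cdot DU\Big)+\Lambda U=\Lambda u-W'(u),\qquad U=g_\sigma\ \text{ on }\partial Z_R .$$
The right-hand side is non-decreasing in $u$, so $T_\sigma\mathcal K\subset\mathcal K$ by the maximum principle. Let $\pi:\R\to[0,1]$ be the nearest point retraction. By the $H^2$ estimate, the map
$$(u,\sigma)\mapsto\big(T_\sigma u,\ \pi(\sigma-u(p_0))\big)$$
from $\mathcal K\times[0,1]$ to itself is continuous and has precompact image. Schauder's theorem provides a fixed point $(u,\sigma)$, and $u$ solves \eqref{AC}. Lemma \ref{hamiltonian} and \eqref{signs} rule out $\sigma=0$ and $\sigma=1$. Thus $\sigma=\sigma-u(p_0)$.
\end{proof}

\subsection{A sharp energy bound}

\begin{lemma}\label{energy}
Let $u=u_\eps$ be given by Lemma \ref{shoot}, and let $Z_R'=\disc_R\times(1-R,R-1)$. Then
$$\limsup_{\eps\to0}\int_{Z_R'}\Big(\frac{2W(u)}\eps+\eps u_z^2\Big)\le8R^2+2C_0R .$$
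Moreover, $\int_{Z_R'}\eps|Du|^2$ stays bounded as $\eps\to0$.
\end{lemma}

\begin{proof}
Let $P=xu_x+yu_y$, and let
$$T=\Big(\frac\eps2|Du|^2+\frac{W(u)}\eps\Big)\mathrm{Id}-\eps\,Du\otimes Du .$$
By \eqref{AC}, $\Div T=\frac\eps2(P+zu_z)\,Du$. We pair this with the vector field $\zeta^2(x,y,0)$, where $\zeta(z)=\min(1,R-|z|)$, and integrate by parts:
\begin{multline*}
\int_{Z_R}\zeta^2\Big(\frac{2W(u)}\eps+\eps u_z^2+\frac\eps2P^2\Big)+\eps\zeta\Big(\frac{z\zeta}2-2\zeta'\Big)u_zP\\
=R\int_{-R}^R\zeta^2\int_{\partial\disc_R}\Big(\frac\eps2|g'|^2+\frac{W(g)}\eps-\frac\eps2u_\rho^2\Big).
\end{multline*}
By \eqref{bdry}, the right-hand side is at most $8R^2+o(1)$.

For $R\ge5$ we have $|z\zeta/2-2\zeta'|\le|z|$. So the mixed term is bounded in absolute value by $\frac\eps2\zeta^2P^2+\frac\eps2z^2u_z^2$. Since $w\ge1$, Lemma \ref{hamiltonian} gives
$$\int_{Z_R}\frac\eps2z^2u_z^2\le2R\int_0^RzI(z)\,dz\le2C_0R .$$
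This proves the first statement. For the second, the proof of Lemma \ref{hamiltonian} shows that $J(u(\cdot,z))\le J(g_\sigma)+I(z)$. By the first statement, the integral of $I$ over $(1-R,R-1)$ is bounded in terms of $R$.
\end{proof}

\subsection{Taking the two limits}
We use the theorem of Hutchinson--Tonegawa \cite{HT} in its Riemannian form, see \cite[Appendix B]{Guaraco}. It applies here because solutions of \eqref{AC} are $S^1$-invariant solutions of the usual Allen--Cahn equation for the metric $|dp|^2+e^{|p|^2/2}d\theta^2$ on $\R^3\times S^1$. For solutions with $|u_\eps|\le1$ and bounded energy, it gives a subsequence $\eps\to0$ along which the following hold in $Z_R'$.
\begin{itemize}
\item The measures $2\eps^{-1}W(u_\eps)\,dp$ converge to the weight of an integral varifold $V_R$ with $\vec H=p^\perp/2$.
\item We have $u_\eps\to2\cdot\mathbf 1_{E_R}-1$ in $L^1_{loc}$ for some set $E_R$. The multiplicity of $V_R$ is odd almost everywhere on the reduced boundary of $E_R$, and even almost everywhere else.
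\item The sets $\{|u_\eps|\le\frac12\}$ converge locally in the Hausdorff sense to the support of $V_R$.
\end{itemize}
Thus $V_R$ is cyclic and symmetric in $\{z=0\}$, and its support contains $p_0$. Since $v_-\le u_\eps\le v_+$, the support lies in $\overline\D\times\R$, and $E_R$ agrees with $\Se$ outside this set. By Lemma \ref{energy},
$$\|V_R\|(Z_R')\le8R^2+2C_0R .$$

Almost every horizontal circle in $Z_R'$, centred on the axis and of radius greater than $\varphi(0)$, meets the reduced boundary of $E_R$ at least four times. Put $r=R-1$. The area formula for the $1$-Lipschitz map $p\mapsto(\rho,z)$ gives
$$\|V_R\|(Z_R'\setminus B_r)\ge4\Big(2Rr-\frac\pi2r^2-2\varphi(0)r\Big).$$
Hence $\|V_R\|(B_r)\le2\pi r^2+CR$, with $C$ independent of $R$. By \eqref{mono},
$$\|V_R\|(B_s)\le\Big(2\pi+\frac CR\Big)s^2\qquad\text{for }s\le R-1 .$$

Now let $R\to\infty$. By \cite{Allard} and \cite{W09}, a subsequence of $V_R$ converges to a cyclic integral varifold $V$ in $\R^3$ with $\vec H=p^\perp/2$ and
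\begin{equation}\label{sharp}
\|V\|(B_s)\le2\pi s^2=\Hm^2(\C\cap B_s)\qquad\text{for all }s>0 .
\end{equation}
It is symmetric in $\{z=0\}$, and its support contains $p_0$ and lies in $\overline\D\times\R$.

Furthermore, $\|V\|$ dominates the perimeter measure of a set that agrees with $\Se$ outside $\overline\D\times\R$. By lower semicontinuity, every limit of the weights of $\sqrt t\,V$ as $t\to0$ dominates the area measure of $\C$. By \eqref{sharp} it equals that measure. So $\sqrt t\,V$ is a Brakke flow that comes out of $\C$.

\begin{proof}[Proof of Theorem \ref{infinite}]
Since $p_0\notin\C$, the varifold $V$ is not $\C$. By Lemma \ref{density}, all Gaussian densities of the flow $\sqrt t\,V$ are less than $2$. By the monotonicity formula, the density of $V$ at a point $p$ is at most the Gaussian density at $(p,1)$. Lemma \ref{regular} now shows that $V$ is a smooth, properly embedded expander $\Sigma_a$ with multiplicity one. It is asymptotic to $\C$.

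The products do not contain $p_0$, and the saddles are not symmetric in $\{z=0\}$. By Theorem \ref{orthogonal}, the genus of $\Sigma_a$ is infinite.

It remains to count congruence classes. Each $\Sigma_a$ is analytic and meets the $x$-axis in a bounded set, hence in a finite set. So the map $a\mapsto\Sigma_a$ is finite-to-one. Suppose that $\Sigma_{a'}=O\Sigma_a+b$ with $O\in O(3)$ and $b\in\R^3$. Comparing the two expander equations, we see that $b$ is everywhere tangent to $\Sigma_{a'}$. If $b\ne0$, then $\Sigma_{a'}$ is a cylinder over a plane curve and has genus zero. Hence $b=0$, and $O$ lies in the finite group of orthogonal maps that preserve $\C$. Thus each congruence class contains $\Sigma_a$ for only finitely many $a$.
\end{proof}

\end{document}
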